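\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[left=2cm,right=2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title[The periodic KP-I equation in the energy space]{Unconditional global well-posedness of the periodic KP-I equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

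\begin{document}

\begin{abstract}
We show that the KP-I equation is globally well-posed in the energy space on every rectangular two-dimensional torus and on the cylinder $\T_x\times\R_y$. Uniqueness holds among all weak solutions of bounded energy, and the flow is Lipschitz in $L^2$ on bounded subsets of the energy space. This closes the logarithmic gap between the conservation laws and the local theory of Zhang, \cite{Zhang}. The proof combines multilinear estimates on frequency dependent time intervals with Yudovich's argument.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the Kadomtsev--Petviashvili I equation
\begin{equation}\label{KP}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\tfrac12\partial_x(u^2)=0
\end{equation}
for a real function $u$ on $X=\T\times Y$. Here $\T=\R/2\pi\Z$, and $Y$ is either a circle $\R/\ell\Z$ of arbitrary length or the real line. As usual, $u$ has mean zero in $x$. Other periods in $x$ and other constant means reduce to this case by scaling and a Galilean transformation. The equation formally conserves the $L^2$-norm and the Hamiltonian
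\[
\mathcal H(u)=\frac12\norm{u}_\E^2-\frac16\int_Xu^3,\qquad
\norm{u}_\E^2:=\norm{\partial_xu}_{L^2}^2+\norm{\partial_x^{-1}\partial_yu}_{L^2}^2 .
\]
The \emph{energy space} $\E$ consists of all $u\in L^2(X)$ with mean zero in $x$ and $\norm{u}_\E<\infty$. Global weak solutions with data in $\E$ are easily obtained by compactness. The difficulty lies in their uniqueness, which is our main result.

\begin{Theorem}\label{ThmUnique}
Let $J$ be a compact interval. If two weak solutions $u,\tilde u\in L^\infty(J;\E)$ of \eqref{KP} agree at one time, then they agree on $J$.
\end{Theorem}

No auxiliary function space and no smallness condition appears in this statement. Together with the conservation laws, it gives global well-posedness.

\begin{Corollary}\label{CorGWP}
For every real $u_0\in\E$, there is exactly one weak solution $u\in L^\infty_{\rm loc}(\R;\E)$ of \eqref{KP} with $u(0)=u_0$. It belongs to $C(\R;\E)$, it conserves $\norm{u}_{L^2}$ and $\mathcal H(u)$, and $\sup_t\norm{u(t)}_\E$ is bounded in terms of $\norm{u_0}_\E$. For each $T>0$, the map $u_0\mapsto u$ is continuous from $\E$ to $C([-T,T];\E)$.
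\end{Corollary}

A refinement of the argument yields quantitative bounds for the flow.

\begin{Theorem}\label{ThmLip}
Let $u,\tilde u$ be the solutions with data $u_0,\tilde u_0$ in a ball of $\E$, and let $s\ge1$. Then
\begin{align}
\norm{u(t)-\tilde u(t)}_{L^2}&\le Ce^{C|t|}\norm{u_0-\tilde u_0}_{L^2},\label{Lip}\\
\norm{|\partial_x|^su(t)}_{L^2}&\le C_se^{C_s|t|}\norm{|\partial_x|^su_0}_{L^2}\label{Reg}
\end{align}
for all $t\in\R$. The constants depend only on $Y$, on the ball and, in \eqref{Reg}, on $s$.
\end{Theorem}

For $\ell=2\pi/\sqrt3$, the exponential growth in \eqref{Lip} does occur, and the estimate fails if the data are only bounded in a Sobolev norm below the energy level, see Remark \ref{RemSharp}.

For the KP-II equation, in which the third term of \eqref{KP} has the opposite sign, Bourgain, \cite{Bourgain}, proved global well-posedness in $L^2(\T^2)$ by a fixed point argument. The KP-I equation has many resonances, and Molinet, Saut and Tzvetkov showed in \cite{MST} that Picard iteration in Sobolev spaces fails for it on $\R^2$. Global well-posedness in the energy space on $\R^2$ is due to Ionescu, Kenig and Tataru, \cite{IKT}, who introduced short time Bourgain spaces for this purpose. Guo and Molinet, \cite{GM}, later obtained unconditional uniqueness there. Robert, \cite{Robert}, reached the energy space on $\R_x\times\T_y$.

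Less is known when the variable $x$ is periodic. Ionescu and Kenig, \cite{IK}, proved global well-posedness on $\T^2$ in a smaller space, which is attached to higher conservation laws. Zhang, \cite{Zhang}, proved local well-posedness on $\T^2$ in a Besov space whose norm is the $\ell^1$-sum of the dyadic energy norms. A logarithmic divergence in the energy estimates separates this space from $\E$, as discussed in \cite{Robert}, and its norm is not controlled by the Hamiltonian. To our knowledge, even local well-posedness in $\E$ on the torus has remained open.

Our strategy comes from a different equation. Burq, G\'erard and Tzvetkov, \cite{BGT}, proved uniqueness of finite energy solutions of the cubic Schr\"odinger equation on compact three-manifolds, and Brze\'zniak, Hornung and Weis, \cite{BHW}, extended this to the stochastic equation. We follow the scheme of \cite{BHW}. Existence is treated separately. An arbitrary solution of bounded energy is cut into dyadic pieces, and each piece is estimated on time intervals whose length is the inverse of its frequency. The logarithm that is lost in summing the pieces is then absorbed by the argument of Yudovich, \cite{Yudovich}.

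For two solutions of \eqref{KP}, the functions $w=u-\tilde u$ and $a=\frac12(u+\tilde u)$ satisfy
\begin{equation}\label{Diff}
\norm{w(t)}_{L^2}^2=\norm{w(0)}_{L^2}^2-\int_0^t\int_X(\partial_xa)\,w^2 .
\end{equation}
A direct use of Gronwall's lemma would require $\partial_xa\in L^1_tL^\infty$, but elements of $\E$ need not even be bounded. We therefore replace the linear Strichartz estimates of \cite{BGT,BHW} by bilinear and trilinear ones. The bilinear estimates show that the part of a weak solution with $x$-frequency $N$ is a superposition of free waves of total size $O(N^{-1})$ on each interval of length $N^{-1}$. The trilinear estimate then turns \eqref{Diff} into
\begin{equation}\label{Yud}
\norm{w(t)}_{L^2}^2\le C_0\norm{w(0)}_{L^2}^2+C_0\,p\int_0^t\big(\norm{w(t')}_{L^2}^2+4^{-p}\big)\df t',\qquad p=1,2,\dots,
\end{equation}
and uniqueness follows as $p\to\infty$.

Dyadic multilinear estimates of this kind go back to \cite{IKT} and, in periodic settings, to \cite{Zhang,Robert}. Their relation to the Loomis--Whitney inequality is developed by Kinoshita, Sanwal and Schippa in \cite{KSS}. We use the parametrization of the resonances by Zakharov and Schulman, \cite{ZS}, to prove a version in which the lowest frequency need not be localized. Theorem \ref{ThmLip} also uses frequency envelopes in the spirit of Tao, \cite{Tao}. All the estimates that we need are proved below.

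Section 2 contains the notation and the multilinear estimates. Theorem \ref{ThmUnique} and Corollary \ref{CorGWP} are proved in Section 3, and Theorem \ref{ThmLip} in Section 4.

\section{Definitions and auxiliary results}

We write $A\lesssim B$ for $A\le CB$, where in this section $C$ depends only on $Y$. The norm of $L^q(X)$ is denoted by $\norm{\cdot}_q$. Functions may be complex valued unless they solve \eqref{KP}.

Let $\Gamma=\frac{2\pi}{\ell}\Z$ or $\Gamma=\R$ be the dual group of $Y$. Frequencies are written $\zeta=(m,\eta)\in\Z\times\Gamma$. We normalize the Haar measure $\mathrm d\zeta$ so that Plancherel's identity holds. In all counting arguments, we only use that
\begin{equation}\label{Haar}
\text{an interval of length $h$ meets $\Gamma$ in a set of measure $\lesssim 1+h$.}
\end{equation}
For $m\ne0$, we put
\[
\omega(\zeta)=m^3+\frac{\eta^2}{m},\qquad \rho(\zeta)=\Big(m^2+\frac{\eta^2}{m^2}\Big)^{1/2},\qquad
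S(t)=e^{\im t\omega(D)},\qquad L=\partial_t-\im\omega(D).
\]
Thus $\norm{f}_\E=\norm{\rho\hat f}_{L^2}$, and \eqref{KP} reads $Lu=-\frac12\partial_x(u^2)$.

The letters $H,K,M,N$ denote numbers in $\{1,2,4,\dots\}$. Let $P_N$ be the Fourier projection onto $N\le|m|<2N$. We abbreviate
\[
f_N=P_Nf,\qquad f_{<A}=\sum_{N<A}f_N,\qquad f_{\sim N}=f_{N/2}+f_N+f_{2N}.
\]
For a sequence $(z_N)$, we similarly set $z_N^*=z_{N/2}+z_N+z_{2N}$. Terms with index $1/2$ are zero.

\begin{Lemma}\label{LemSob}
For $f\in\E$, we have $\norm{f_N}_2\le N^{-1}\norm{f}_\E$ and
\[
\norm{f}_4\lesssim\norm{f}_\E,\qquad \norm{f}_3^2\lesssim\norm{f}_2\norm{f}_\E,\qquad
\norm{P_M(f^2)}_2\lesssim M^{-1/2}\norm{f}_\E^2 .
\]
\end{Lemma}

\begin{proof}
Let $\norm{f}_\E=1$. The first bound is clear. By \eqref{Haar},
\begin{equation}\label{rho}
\int_\Gamma\rho(m,\eta)^{-2}\df\eta=\int_\Gamma\frac{m^2}{m^4+\eta^2}\df\eta\lesssim1,\qquad m\neq0,
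\end{equation}
so that $\norm{f_N}_\infty\lesssim N^{1/2}$. Interpolation gives $\norm{f_N}_4\lesssim N^{-1/4}$ and $\norm{f_N}_3\lesssim N^{1/6}\min(\norm{f}_2,N^{-1})^{2/3}$, and we sum over $N$. Finally,
\[
P_M(f^2)=\sum_{N\ge M/2}P_M\big(f_N(f_{<N}+f_{<2N})\big),
\]
and the term with index $N$ is $O(N^{-1/2})$ in $L^2$.
\end{proof}

\begin{Definition}
A \emph{weak solution} on a compact interval $J$ is a real function $u\in L^\infty(J;\E)$ which satisfies \eqref{KP} in the sense of distributions.
\end{Definition}

\begin{Remark}\label{RemCont}
For a weak solution, $Lu_N=-\frac12\partial_xP_N(u^2)$ lies in $L^\infty(J;L^2)$. Hence $S(-t)u_N(t)$ is Lipschitz with values in $L^2$, after a change on a null set of times. The series $\sum_Nu_N$ converges uniformly in $L^2$. Therefore $u$ is continuous in $L^2$ and weakly continuous in $\E$, and its value at each time is well defined.
\end{Remark}

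The following norm measures how well a function is described by free waves.

\begin{Definition}
Let $I$ be a compact interval. If $v$ has mean zero in $x$ and $S(-t)v(t)$ is absolutely continuous on $I$ with values in $L^2$, we set
\[
\norm{v}_I:=\sup_{t\in I}\norm{v(t)}_2+\int_I\norm{Lv(t)}_2\df t .
\]
\end{Definition}

This quantity is monotone and subadditive in $I$, and
\begin{equation}\label{min}
\norm{v}_I\le\min_{t\in I}\norm{v(t)}_2+2|I|^{1/2}\norm{Lv}_{L^2(I\times X)}.
\end{equation}
Duhamel's formula gives
\begin{equation}\label{atoms}
v(t)=S(t)f+\int_I\mathbf 1_{\{t\ge t'\}}S(t)g(t')\df t',\qquad \norm{f}_2+\int_I\norm{g(t')}_2\df t'\le\norm{v}_I .
\end{equation}
Hence a multilinear estimate for free waves which holds on all subintervals of $I$ extends to general functions, with $\norm{v}_I$ in place of the $L^2$-norm of the datum.

\begin{Lemma}\label{LemBil}
Let $|I|\le1/N$.
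\begin{enumerate}
\item[a)] For $K\le N$ and all $M$,
\[
\norm{P_M(v_K\tilde v_N)}_{L^2(I\times X)}\lesssim (KN)^{1/4}M^{-1/2}\norm{v_K}_I\norm{\tilde v_N}_I .
\]
\item[b)] If $f\in\E$ and $f=f_{<N/4}$, then
\[
\norm{(S(t)f)\,v_N}_{L^2(I\times X)}\lesssim N^{-1/2}\norm{f}_\E\norm{v_N}_I .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Step 1.} By \eqref{atoms}, it suffices to treat a product $S(t)f\cdot S(t)g_N$ on $I=[0,1/N]$. We multiply it by $\psi(Nt)$, where $\psi$ is a Schwartz function with $|\psi|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. The space-time Fourier transform of the result at $(\tau,\zeta)$ is an integral over the set
\[
\mathcal A=\big\{\zeta_1:\ 0<|m_1|<2N,\ N\le|m_2|<2N,\ |\omega(\zeta_1)+\omega(\zeta_2)-\tau|\le N\big\},\qquad\zeta_2:=\zeta-\zeta_1 .
\]
We apply the Cauchy--Schwarz inequality in $\zeta_1$ and then integrate in $(\tau,\zeta)$. Since $\norm{\psi(N\cdot)}_{L^2}^2\lesssim N^{-1}$, the two claims follow from the bounds
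\begin{align}
\big|\mathcal A\cap\{K\le|m_1|<2K\}\big|&\lesssim K^{1/2}N^{3/2}|m|^{-1},\label{count1}\\
\int_{\mathcal A\cap\{|m_1|<N/4\}}\rho(\zeta_1)^{-2}\df\zeta_1&\lesssim1,\label{count2}
\end{align}
uniformly in $\tau$ and in $\zeta=(m,\eta)$ with $0<|m|<4N$.

\emph{Step 2.} Put $q=m_1m_2$, $\nu=\eta_1-m_1\eta/m$ and $j=m_1-m/2=(m_1-m_2)/2$. Then $q=m^2/4-j^2$ and
\[
\omega(\zeta_1)+\omega(\zeta_2)-\omega(\zeta)=m\big(\nu^2/q-3q\big).
\]
With a number $D_0$ that depends only on $(\tau,\zeta)$, the last condition in $\mathcal A$ becomes
\begin{equation}\label{level}
|\nu^2-qD_j|\le h,\qquad D_j:=D_0-3j^2,\qquad h:=N|q|/|m|\ge|q|/4 .
\end{equation}
For fixed $m_1$, this confines $\nu$ to at most two intervals of length $\lesssim h(h+|qD_j|)^{-1/2}$. By \eqref{Haar}, the slice $\mathcal A_{m_1}\subset\Gamma$ of $\mathcal A$ satisfies
\begin{equation}\label{slice}
|\mathcal A_{m_1}|\lesssim1+\frac{N^{3/2}|m_1|^{1/2}}{|m|}\,(1+|D_j|)^{-1/2}.
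\end{equation}

We claim that the sum of $(1+|D_j|)^{-1/2}$ over the nonempty slices is bounded. In each of the two ranges $N/4\le\pm j<2N$, the numbers $D_j$ are at least $N$ apart. These ranges contribute $\lesssim1+\sum_{1\le i\le2N}(iN)^{-1/2}\lesssim1$. If $|j|<N/4$, then $m_1$ and $m_2$ have the same sign, so $q>0$ and $|m|\ge N$. In this case \eqref{level} forces $D_j\ge-1$, that is, $|j|\le r$ with $3r^2=D_0+1$. Since $1+|D_j|\ge3r(r-|j|)$, these $j$ contribute $\lesssim1+\sum_{1\le i\le r}(ir)^{-1/2}\lesssim1$. This proves the claim. Summing \eqref{slice} and using $K\lesssim K^{1/2}N^{3/2}/|m|$, we obtain \eqref{count1}.

If $|m_1|<N/4$, then $|m|\ge N/2$ and $|j|\ge N/4$. Hence $|D_j|\ge N$ for all but a bounded number of $m_1$. Each exceptional slice contributes $O(1)$ to \eqref{count2}, by \eqref{rho}. Every other slice contributes at most $m_1^{-2}|\mathcal A_{m_1}|\lesssim|m_1|^{-3/2}$, which is summable.
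\end{proof}

For a measurable symbol $\chi$, we define
\[
T_\chi(f_1,f_2,f_3)=\iint\chi(\zeta_1,\zeta_2)\,\hat f_1(\zeta_1)\hat f_2(\zeta_2)\hat f_3(-\zeta_1-\zeta_2)\df\zeta_1\df\zeta_2 ,
\]
so that $T_1(f_1,f_2,f_3)=\int_Xf_1f_2f_3$. Here and in the next lemma, the indices $1,2,3$ are labels and not frequencies. If $\chi$ is bounded and $f_i\in\E$, the integral converges absolutely, by Lemma \ref{LemSob} applied to $\mathcal F^{-1}|\hat f_i|$.

\begin{Lemma}\label{LemTri}
Let $|I|\le1/N$, $|\chi|\le1$ and $v_1,v_2,v_3\in L^\infty(I;\E)$. Assume that the frequencies of $v_2$ and $v_3$ satisfy $N/2\le|m|<4N$. Then
\[
\Big|\int_IT_\chi(v_1,v_2,v_3)\df t\Big|\lesssim N^{-1}\norm{v_1}_I\norm{v_2}_I\norm{v_3}_I .
\]
\end{Lemma}

\begin{proof}
By truncation in frequency and \eqref{atoms}, we may assume that $v_i=S(t)f_i$, where $\hat f_i$ has bounded support and $\norm{f_i}_2=1$. Let $F_1=|\hat f_1|$, $F_2=|\hat f_2|$ and $F_3=|\hat f_3(-\cdot)|$. With $\zeta=\zeta_1+\zeta_2$ and $\Omega=\omega(\zeta_1)+\omega(\zeta_2)-\omega(\zeta)$, the left-hand side is at most
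\[
\iint\min\big(N^{-1},2|\Omega|^{-1}\big)F_1(\zeta_1)F_2(\zeta_2)F_3(\zeta)\df\zeta_1\df\zeta_2 .
\]
We introduce
\[
\alpha(\zeta)=\frac{\eta}{\sqrt3\,m}+m,\qquad\beta(\zeta)=\frac{\eta}{\sqrt3\,m}-m,\qquad
d=\beta(\zeta_1)-\alpha(\zeta_2),\qquad d'=\alpha(\zeta_1)-\beta(\zeta_2).
\]
A direct computation gives
\begin{equation}\label{algebra}
\Omega=\frac{3m_1m_2}{m}\,d\,d',\qquad d'-d=2m,\qquad\alpha(\zeta)=\alpha(\zeta_1)-\frac{m_2}{m}\,d .
\end{equation}
In particular $\max(|d|,|d'|)\ge|m|$, and therefore
\[
\min\big(N^{-1},2|\Omega|^{-1}\big)\lesssim N^{-1}\sum_{\lambda=1,2,4,\dots}\lambda^{-1}\big(\mathbf 1_{\{|m_1d|\le\lambda\}}+\mathbf 1_{\{|m_1d'|\le\lambda\}}\big).
\]
The reflection $(\zeta_1,\zeta_2)\mapsto(-\zeta_1,-\zeta_2)$ exchanges $d$ and $d'$. Thus it suffices to show
\begin{equation}\label{lambda}
\iint_{|m_1d|\le\lambda}F_1(\zeta_1)F_2(\zeta_2)F_3(\zeta)\df\zeta_1\df\zeta_2\lesssim\lambda^{3/4}.
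\end{equation}

On the domain of integration, \eqref{algebra} gives $|m_1||\alpha(\zeta)-\alpha(\zeta_1)|\le8\lambda$. By the Cauchy--Schwarz inequality in $\zeta_2$, the integral is at most $\int F_1g_2g_3\df\zeta_1\le\norm{g_2g_3}_{L^2}$, where
\[
g_2(\zeta_1)^2=\int_{|m_1||\alpha(\zeta')-\beta(\zeta_1)|\le\lambda}F_2(\zeta')^2\df\zeta',\qquad
g_3(\zeta_1)^2=\int_{|m_1||\alpha(\zeta')-\alpha(\zeta_1)|\le8\lambda}F_3(\zeta')^2\df\zeta' .
\]
Fubini's theorem yields
\[
\norm{g_2g_3}_{L^2}^2\le\sup_{r,r'\in\R}\big|\{\zeta_1:\ |m_1||\beta(\zeta_1)-r|\le\lambda,\ |m_1||\alpha(\zeta_1)-r'|\le8\lambda\}\big| .
\]
In this set we have $|m_1||2m_1+r-r'|\le9\lambda$. One of the two factors is at most $3\lambda^{1/2}$, which leaves $O(\lambda^{1/2})$ values of $m_1$. For each of them, $\eta_1$ lies in an interval of length $2\sqrt3\,\lambda$. So the set has measure $O(\lambda^{3/2})$, and \eqref{lambda} follows.
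\end{proof}

\section{Uniqueness}

From now on, $u$ and $\tilde u$ are weak solutions on a compact interval $J$ whose norms in $L^\infty(J;\E)$ are at most $R$. Constants may depend on $Y$ and $R$, but not on $J$. The central step is to control the numbers
\[
c_N(u):=N\sup\big\{\norm{u_N}_I:\ I\subset J,\ |I|\le1/N\big\}
\]
by the energy alone.

\begin{Proposition}\label{PropShort}
For $q\in\{2,\infty\}$, we have
\begin{equation}\label{cq}
\norm{(c_N(u))_N}_{\ell^q}\lesssim1+\big\Vert\big(N\sup_{t\in J}\norm{u_N(t)}_2\big)_N\big\Vert_{\ell^q}.
\end{equation}
In particular, $c_N(u)\lesssim1$. Moreover, if $I\subset J$ and $|I|\le1/N$, then
\begin{align}
\norm{u_{<A}\,v_N}_{L^2(I\times X)}&\lesssim N^{-1/2}\norm{v_N}_I,\qquad A\le N/4,\label{lowhigh}\\
\norm{\partial_xu_{<N}}_I&\lesssim1.\label{lowsum}
\end{align}
\end{Proposition}

\begin{proof}
\emph{Step 1.} Lemma \ref{LemSob} gives $\norm{Lu_K(t)}_2\lesssim K^{1/2}$. Hence
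\begin{equation}\label{crude}
\norm{u_K}_I\lesssim K^{-1}+K^{1/2}|I|,\qquad I\subset J .
\end{equation}
Let $|I|\le1/N$ and $t_0=\min I$. On $I$, we write
\[
u_{<A}(t)=S(t-t_0)u_{<A}(t_0)+\sum_{K<A}r_K(t),\qquad r_K(t)=\int_{t_0}^tS(t-t')Lu_K(t')\df t',
\]
so that $\norm{r_K}_I\lesssim K^{1/2}/N$. We apply Lemma \ref{LemBil} b) to the free wave. To $r_Kv_N$ we apply Lemma \ref{LemBil} a), where only $M\in\{N/2,N,2N\}$ occur. This gives
\[
\norm{u_{<A}v_N}_{L^2(I\times X)}\lesssim N^{-1/2}\Big(1+\sum_{K<A}(K/N)^{3/4}\Big)\norm{v_N}_I ,
\]
and \eqref{lowhigh} is proved.

\emph{Step 2.} We decompose the nonlinearity as
\begin{equation}\label{para}
P_M(u^2)=2P_M(u_{<M/8}\,u_{\sim M})+\sum_{K,N\ge M/8}P_M(u_Ku_N).
\end{equation}
Only terms with $K/16\le N\le16K$ contribute to the sum. Let $|I|\le1/M$, and consider such a term with $K\le N$. We divide $I$ into $O(N^{3/2}/M)$ intervals $I'$ of length at most $N^{-3/2}$. By \eqref{crude}, $\norm{u_K}_{I'}+\norm{u_N}_{I'}\lesssim N^{-1}$. Lemma \ref{LemBil} a) therefore gives
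\[
\norm{P_M(u_Ku_N)}_{L^2(I\times X)}\lesssim\big(N^{3/2}/M\big)^{1/2}(N/M)^{1/2}N^{-2}=M^{-1}N^{-3/4}.
\]
For the first term in \eqref{para}, we use \eqref{lowhigh} on the two halves of $I$. Altogether,
\begin{equation}\label{square}
\norm{P_M(u^2)}_{L^2(I\times X)}\lesssim M^{-1/2}\sum_{M/2\le N\le2M}\norm{u_N}_I+M^{-7/4},\qquad|I|\le1/M .
\end{equation}

\emph{Step 3.} For $\delta\in(0,1]$, let $z_M$ be the supremum of $\norm{u_M}_I$ over all $I\subset J$ with $|I|\le\delta/M$. For such $I$, we have $\int_I\norm{Lu_M}_2\le(\delta M)^{1/2}\norm{P_M(u^2)}_{L^2(I\times X)}$. Hence \eqref{square} implies
\[
z_M\le\sup_{t\in J}\norm{u_M(t)}_2+C\delta^{1/2}z_M^*+CM^{-5/4}
\]
with $C$ independent of $\delta$. We multiply by $\min(M,H)$ and take the $\ell^q$-norm in $M$. The left-hand side is finite, since $z_M\lesssim M^{-1/2}$ by \eqref{crude}. For a small $\delta$ that does not depend on $H$, the term with $z^*_M$ can be absorbed. We let $H\to\infty$ and use $c_M(u)\le\lceil1/\delta\rceil Mz_M$ to obtain \eqref{cq}.

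Inserting $c_N(u)\lesssim1$ into \eqref{square}, we find $\norm{P_K(u^2)}_{L^2(I\times X)}\lesssim K^{-3/2}$ for $|I|\le1/K$. If $|I|\le1/N$, it follows that
\[
\norm{\partial_xu_{<N}}_I\lesssim1+\sum_{K<N}K^2N^{-1/2}K^{-3/2}\lesssim1 .\qedhere
\]
\end{proof}

Next, we reassemble the short intervals. As in \cite{BGT,BHW}, the local norms are summed in squares, so that they can be compared with a norm in $L^2_t$.

\begin{Notation}
Let $J=[0,t]$ with $t>0$, and let $\delta\in(0,1]$. We write $\norm{\cdot}_{2,J}$ for the norm of $L^2(J\times X)$. Let $\mathcal I_N$ be the partition of $J$ by the points $t-k\delta/N$, $k\in\N$, and put
\[
[v]_N:=\Big(\frac1N\sum_{I\in\mathcal I_N}\norm{v}_I^2\Big)^{1/2}.
\]
\end{Notation}

For $H\ge N$, each interval of $\mathcal I_N$ is a union of at most $H/N$ intervals of $\mathcal I_H$. Moreover, all intervals of $\mathcal I_N$ have length $\delta/N$, except possibly the one containing $0$. With \eqref{min}, these two facts give
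\begin{gather}
[v]_H\le[v]_N\qquad\text{for }H\ge N,\label{mono}\\
[v]_N\le\delta^{-1/2}\norm{v}_{2,J}+N^{-1/2}\norm{v(0)}_2+2\delta^{1/2}N^{-1}\norm{Lv}_{2,J}.\label{avg}
\end{gather}
Proposition \ref{PropShort} also shows that $[u_N]_N\le C(\delta,t)N^{-1}$. For this reason, all sums that are absorbed below are finite.

We set $a=\frac12(u+\tilde u)$, $w=u-\tilde u$ and
\[
c_K=c_K(u)+c_K(\tilde u),\qquad\gamma_N=\sum_K\min(N/K,K/N)^{1/4}c_K .
\]
Then $c_N\le\gamma_N\lesssim1$, $\norm{\gamma}_{\ell^2}\lesssim\norm{c}_{\ell^2}$ and $2^{-1/4}\le\gamma_{2N}/\gamma_N\le2^{1/4}$, unless both solutions vanish.

\begin{Lemma}\label{LemSum}
Suppose that $v_N\in L^\infty(J;\E)$ and $z_N:=[v_N]_N<\infty$ for all $N$. Then, with constants independent of $\delta$,
\begin{align}
\norm{P_M(a_{<M/8}\,v_{\sim M})}_{2,J}&\lesssim z_M^*,\label{S1}\\
\norm{P_M(a_Kv_N)}_{2,J}&\lesssim M^{-1/2}(N/K)^{1/4}c_Kz_N,\qquad N\le16K,\label{S2}\\
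\Big|\int_JT_\chi(\partial_xa,v_N,v_{\sim N})\df t'\Big|&\lesssim\norm{\chi}_{L^\infty}z_Nz_N^* .\label{S3}
\end{align}
\end{Lemma}

\begin{proof}
For \eqref{S1}, we square \eqref{lowhigh} and sum over $I\in\mathcal I_N$, for each $N\in\{M/2,M,2M\}$. For \eqref{S2}, we apply Lemma \ref{LemBil} a) on the intervals of $\mathcal I_{16K}$ and use \eqref{mono}:
\[
\norm{P_M(a_Kv_N)}_{2,J}^2\lesssim\frac{(KN)^{1/2}}{M}\,\frac{c_K^2}{K^2}\sum_{I\in\mathcal I_{16K}}\norm{v_N}_I^2\lesssim\frac{(N/K)^{1/2}}{M}\,c_K^2z_N^2 .
\]
In \eqref{S3}, only $a_{<8N}$ contributes. By Lemma \ref{LemTri} and \eqref{lowsum}, the integral over $I\in\mathcal I_{8N}$ is $\lesssim N^{-1}\norm{\chi}_{L^\infty}\norm{v_N}_I\norm{v_{\sim N}}_I$. We sum with the Cauchy--Schwarz inequality and \eqref{mono}.
\end{proof}

\begin{Proposition}\label{PropDiff}
For $J=[0,t]$, we have
\[
\norm{w(t)}_2\lesssim B:=\norm{w(0)}_2+\norm{w}_{2,J}+\sum_N\gamma_N\norm{w_N}_{2,J}.
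\]
\end{Proposition}

\begin{proof}
\emph{Step 1.} Put $z_N=[w_N]_N$ and $\Sigma=\sum_N\gamma_Nz_N$. The difference solves $Lw=-\partial_x(aw)$, and
\[
P_M(aw)=P_M(a_{<M/8}\,w_{\sim M})+\sum_{K\ge M/8}\ \sum_{N\le16K}P_M(a_Kw_N).
\]
By \eqref{S1} and \eqref{S2},
\begin{equation}\label{aw}
\norm{P_M(aw)}_{2,J}\lesssim z_M^*+M^{-1/2}\Sigma .
\end{equation}
Hence \eqref{avg} gives
\[
z_M\le\delta^{-1/2}\norm{w_M}_{2,J}+M^{-1/2}\norm{w_M(0)}_2+C\delta^{1/2}\big(z_M^*+M^{-1/2}\Sigma\big).
\]
We fix a small $\delta$, depending only on $Y$ and $R$. Multiplying by $\gamma_M$, summing and absorbing the last term, we get $\Sigma\lesssim B$. Taking the $\ell^2$-norm of the same inequality, we then get $\norm{z}_{\ell^2}\lesssim B$. Now \eqref{aw} shows that $\sum_M\norm{P_M(aw)}_{2,J}^2\lesssim B^2$, and we apply \eqref{avg} to $w_{<N/2}$. In summary,
\begin{equation}\label{zB}
\Sigma+\norm{z}_{\ell^2}+\sup_N\,[w_{<N/2}]_N\lesssim B .
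\end{equation}

\emph{Step 2.} By Remark \ref{RemCont},
\[
\norm{w_{<N}(t)}_2^2-\norm{w_{<N}(0)}_2^2=2\int_J\int_Xaw\,\partial_xw_{<N}.
\]
The functions $a,w$ are bounded in $L^4$, and $\partial_xa,\partial_xw$ are bounded in $L^2$. We may therefore let $N\to\infty$ and integrate by parts in $x$, which proves \eqref{Diff}. Since $w^2=\sum_Nw_N(w_{\sim N}+2w_{<N/2})$, we obtain
\[
\norm{w(0)}_2^2-\norm{w(t)}_2^2=\sum_N\int_J\Big(T_1(\partial_xa,w_N,w_{\sim N})+2\,T_1(w_{<N/2},w_N,\partial_xa_{\sim N})\Big)\df t' .
\]
The integral of the first term is $O(z_Nz_N^*)$ by \eqref{S3}. For the second, we apply Lemma \ref{LemTri} on each $I\in\mathcal I_{2N}$, where $\norm{\partial_xa_{\sim N}}_I\lesssim\gamma_N$. By \eqref{mono}, its integral is $O(\gamma_Nz_N[w_{<N/2}]_N)$. In view of \eqref{zB}, the sum over $N$ is $O(B^2)$.
\end{proof}

At this stage we only know that $\gamma$ is bounded, so the last term of $B$ exceeds $\norm{w}_{2,J}$ by the square root of a logarithm. This is the situation for which Yudovich's argument is designed.

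\begin{proof}[Proof of Theorem \ref{ThmUnique}]
The equation is invariant under time translations and under $u(t,x,y)\mapsto u(-t,-x,y)$. So we may assume that the solutions are given on $[0,T]$ and compare them with their values at time $0$. Let $G(t)=\norm{w(t)}_2^2$, and let $p\ge1$ be an integer. We use the Cauchy--Schwarz inequality for the $p$ frequencies $N<2^p$, and $\norm{w_N}_2\le2R/N$ for the others. For $J=[0,t]$, this gives
\[
\sum_N\gamma_N\norm{w_N}_{2,J}\lesssim\Big(p\int_0^tG\Big)^{1/2}+t^{1/2}2^{-p}.
\]
Thus Proposition \ref{PropDiff} implies \eqref{Yud} with a constant $C_0=C_0(Y,R)$. Gronwall's lemma, applied to $G+4^{-p}$, yields
\begin{equation}\label{stab}
G(t)\le\big(C_0G(0)+4^{-p}\big)e^{C_0pt}\le C_0e^pG(0)+(e/4)^p,\qquad0\le t\le\min(T,1/C_0).
\end{equation}
If $G(0)=0$, we let $p\to\infty$ and find $G=0$ on this interval. Finitely many repetitions cover $[0,T]$.
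\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGWP}]
\emph{Step 1.} Let $\Pi_n$ be the Fourier projection onto the bounded set $\{m\neq0,\ \rho\le n\}$. The problem
\[
Lu^n=-\tfrac12\partial_x\Pi_n\big((u^n)^2\big),\qquad u^n(0)=\Pi_nu_0,
\]
is an ordinary differential equation in $\Pi_nL^2$ which conserves $\norm{u^n}_2$ and $\mathcal H(u^n)$. By Lemma \ref{LemSob}, $|\int f^3|\lesssim\norm{f}_2^{3/2}\norm{f}_\E^{3/2}$. So $u^n$ is global, and $\sup_{n,t}\norm{u^n(t)}_\E$ is bounded in terms of $\norm{u_0}_\E$.

We have $\E\subset H^{1/2}(X)$, because $\rho^2\ge\max(m^2,2|\eta|)$. Also, $\partial_tu^n$ is bounded in $H^{-2}(X)$. By the theorems of Arzel\`a--Ascoli and Rellich, a subsequence satisfies $u^n(t)\to u(t)$ for every $t$, weakly in $\E$ and strongly in $L^2_{\rm loc}$. Then $u^n(t)^2\rightharpoonup u(t)^2$ in $L^2$, and $u$ is a weak solution with $u(0)=u_0$. It is unique by Theorem \ref{ThmUnique}.

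\emph{Step 2.} Formula \eqref{Diff} with $\tilde u=0$ shows that $\norm{u(t)}_2=\norm{u_0}_2$. Hence $u^n(t)\to u(t)$ in $L^2$, and by Lemma \ref{LemSob} also in $L^3$. It follows that $\mathcal H(u(t))\le\mathcal H(u_0)$. The same construction started from $u(t)$ reproduces $u$, by uniqueness, and gives the reverse inequality. Since $u$ is continuous in $L^3$, the conservation of $\mathcal H$ shows that $\norm{u(t)}_\E$ is continuous. Together with weak continuity, this gives $u\in C(\R;\E)$.

\emph{Step 3.} Let $u^{(k)}$ be solutions with $u^{(k)}(0)\to u_0$ in $\E$. Iterating \eqref{stab}, we get $u^{(k)}\to u$ in $C([-T,T];L^2)$. If $t_k\to t$ in $[-T,T]$, then $u^{(k)}(t_k)\to u(t)$ in $L^2$, in $L^3$ and weakly in $\E$. By the conservation of $\mathcal H$, the norms in $\E$ converge as well. Thus $u^{(k)}(t_k)\to u(t)$ in $\E$, which proves convergence in $C([-T,T];\E)$.
\end{proof}

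\section{Regularity and Lipschitz dependence}

We now show that the distribution of a solution over the frequencies changes slowly. This improves the bound on $\gamma$ from $\ell^\infty$ to $\ell^2$ and removes the logarithm from the difference estimate. For $s\ge1$ and $A\ge1$, let $\Lambda=\Lambda_{s,A}$ be the Fourier multiplier with symbol
\[
\Lambda(m)=|m|^{1/8}\min(|m|,A)^{s-1/8}.
\]
This symbol increases with $|m|$ and satisfies $2^{1/8}\Lambda(m)\le\Lambda(2m)\le2^s\Lambda(m)$.

\begin{Proposition}\label{PropWeight}
For $J=[0,t]$, we have $\norm{\Lambda u(t)}_2\le C_se^{C_st}\norm{\Lambda u(0)}_2$, where $C_s$ does not depend on $A$.
\end{Proposition}

\begin{proof}
\emph{Step 1.} In this proof, constants may also depend on $s$. Let $z_N=[\Lambda u_N]_N$, which is comparable to $\Lambda(N)[u_N]_N$ and therefore square summable. We estimate \eqref{para} by \eqref{S1} and \eqref{S2} with $a=v=u$, and obtain
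\[
\Lambda(M)\norm{P_M(u^2)}_{2,J}\lesssim\sum_{N\ge M/8}\frac{\Lambda(M)}{\Lambda(N)}z_N\lesssim\sum_{N\ge M/8}(M/N)^{1/8}z_N .
\]
The $\ell^2$-norm in $M$ of the right-hand side is $O(\norm{z}_{\ell^2})$. For a small $\delta=\delta(Y,R,s)$, inequality \eqref{avg} thus gives
\begin{equation}\label{zLambda}
\norm{z}_{\ell^2}\lesssim\norm{\Lambda u(0)}_2+\norm{\Lambda u}_{2,J}.
\end{equation}

\emph{Step 2.} Let $\phi(m)=m\Lambda(m)^2$ and $m_3=-m_1-m_2$. We sum the identities $\frac{\mathrm d}{\mathrm dt}\norm{\Lambda u_N}_2^2=\int_Xu^2\,\partial_x\Lambda^2u_N$ over $N$ and symmetrize in the three frequencies. This yields
\[
\norm{\Lambda u(t)}_2^2-\norm{\Lambda u(0)}_2^2=\int_JT_\sigma(u,u,u)\df t',\qquad\sigma=\frac{\im}{3}\big(\phi(m_1)+\phi(m_2)+\phi(m_3)\big).
\]
The integrals converge absolutely. Indeed, by Lemma \ref{LemSob} for $\mathcal F^{-1}|\hat u|$, the term with index $N$ contributes at most $C(A)N^{-1/2}N^{5/4}N^{-1}$.

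By symmetry, we may restrict the integral to $|m_1|\le\min(|m_2|,|m_3|)$ if we multiply the symbol by a factor between $1$ and $3$. In this region $\frac12\le|m_3/m_2|\le2$. The function $\phi$ is odd, and $|\phi'|\le(2s+1)\Lambda^2$. Hence
\[
|\sigma|\le|\phi(m_1)|+|\phi(m_2)-\phi(m_2+m_1)|\lesssim|m_1|\Lambda(m_2)\Lambda(m_3).
\]
Consequently, there is a symbol $\chi$ with $|\chi|\lesssim1$ such that
\[
\norm{\Lambda u(t)}_2^2-\norm{\Lambda u(0)}_2^2=\sum_N\int_JT_\chi(\partial_xu,\Lambda u_N,\Lambda u_{\sim N})\df t' .
\]
By \eqref{S3}, the right-hand side is $O(\norm{z}_{\ell^2}^2)$. We conclude with \eqref{zLambda} and Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLip}]
By Corollary \ref{CorGWP}, one bound $R$ is valid for all times, and by reflection we may take $t\ge0$. Letting $A\to\infty$ in Proposition \ref{PropWeight} gives \eqref{Reg}.

Now let $J=[0,t]$ with $t\le1$. We use Proposition \ref{PropWeight} with $s=2$ and $A=N$. Since $N^2\norm{u_N}_2\le\norm{\Lambda_{2,N}u}_2$ and
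\[
\sum_NN^{-2}\Lambda_{2,N}(m)^2=\sum_{N\ge|m|}m^4N^{-2}+\sum_{N<|m|}|m|^{1/4}N^{7/4}\lesssim m^2,
\]
we obtain
\[
\sum_NN^2\sup_{t'\in J}\norm{u_N(t')}_2^2\lesssim\norm{\partial_xu(0)}_2^2\le R^2 .
\]
The same holds for $\tilde u$. By \eqref{cq} with $q=2$, it follows that $\norm{\gamma}_{\ell^2}\lesssim1$. Proposition \ref{PropDiff} and the Cauchy--Schwarz inequality now give
\[
\norm{w(t)}_2^2\lesssim\norm{w(0)}_2^2+\int_0^t\norm{w(t')}_2^2\df t',\qquad0\le t\le1 .
\]
Gronwall's lemma and iteration over unit intervals prove \eqref{Lip}.
\end{proof}

\begin{Remark}\label{RemSharp}
We show that \eqref{Lip} is optimal in two respects when $\ell=2\pi/\sqrt3$. The phases $\theta_\pm=Nx\pm\sqrt3N^2y+4N^3t$ and $\theta_0=\theta_++\theta_-$ all satisfy $Le^{\im\theta}=0$. Let $(f,g)$ solve
\[
f'=-\tfrac12fg,\qquad g'=f^2,
\]
which conserves $2f^2+g^2$, and put
\[
v=N^{-1}\big(f(t)(\cos\theta_++\cos\theta_-)+g(t)\sin\theta_0\big).
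\]
Then $Lv+\frac12\partial_x(v^2)$ contains only the phases $2\theta_\pm$, $2\theta_0$, $\theta_0+\theta_\pm$ and their negatives, with amplitudes $O(N^{-1})$. On these three types of exponentials, $L$ acts as multiplication by $-6\im N^3$, $-48\im N^3$ and $-16\im N^3$. Dividing the amplitudes by these factors, we find a corrector of size $O(N^{-4})$ which reduces the error in the equation to $O(N^{-4})$. The corrected function has an $x$-derivative bounded uniformly in $N$. The $L^2$ energy estimate then shows that the solution $u$ with $u(0)=v(0)$ satisfies $\norm{u(t)-v(t)}_2=O(N^{-4})$ for fixed $t$, $f(0)$ and $g(0)$.

Compare the data $(f,g)(0)=(0,-b)$ and $(\varepsilon,-b)$ with $b>0$. The first is an equilibrium. For the second, $f(t)/\varepsilon\to e^{bt/2}$ as $\varepsilon\to0$. Letting first $N\to\infty$ and then $\varepsilon\to0$, we see that the Lipschitz constant at time $t$ on the ball of radius $Cb$ in $\E$ is at least $e^{bt/2}$. For $s<1$, the same data satisfy $\norm{\rho^s\hat v(0)}_{L^2}\lesssim bN^{s-1}\to0$. Since $b$ is arbitrary, the flow at a time $t>0$ is not Lipschitz in $L^2$ on any ball about the origin in this weaker norm. This does not exclude well-posedness below the energy space, which we leave open.
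\end{Remark}

\end{document}
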